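\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Complete ionisation of finite-range potentials by time-periodic electric fields}

\vspace{3mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a quantum particle bound by an arbitrary bounded potential of compact support is completely ionised by a monochromatic electric field of any nonzero strength, any frequency and any polarisation, in every dimension. The same holds for finite sums of harmonics and, in dimension at least two, for every continuous periodic field of mean zero and sufficiently large amplitude. The proof treats the problem as one with a moving source, and inverts the associated global relation for large complex values of the spectral parameter. We also construct analytic periodic fields which fail to ionise a state bound to the end point of a half-line.
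\end{abstract}

\section{Introduction}

We develop a method for deciding whether a particle can stay bound in a periodic electric field which is not small. The model is the AC Stark equation
\begin{equation}\label{stark}
iu_t=-\Delta u+V(y)u+{\cal E}(t)\cdot y\,u,\qquad y\in\R^d .
\end{equation}
The potential $V$ is real, bounded and measurable, and vanishes for $|y|>R$, where $R>0$. The field ${\cal E}$ is real, has period $T=2\pi/\omega$, and has mean zero. Let
$$
l(t)=\sum_{j\neq0}l_je^{-ij\omega t}
$$
be the periodic solution of $l''=2{\cal E}$ with mean zero. The Kramers--Henneberger substitution
$$
u(y,t)=e^{-\frac i2 l'(t)\cdot y-\frac i4\int_0^t|l'|^2}\,\phi(y+l(t),t)
$$
replaces the field by a motion of the potential:
\begin{equation}\label{kh}
i\phi_t+\Delta\phi=V(x-l(t))\,\phi .
\end{equation}
We work with (\ref{kh}), which makes sense for any continuous periodic $l$ of mean zero. A {\em bound state} is a nonzero distributional solution $\phi\in L^2_{\rm loc}(\R;L^2(\R^d))$ such that
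$$
\phi(x,t+T)=e^{-i\sigma T}\phi(x,t)\quad\hbox{for some }\sigma\in\R .
$$

Scattering theory describes the solutions orthogonal to the bound states \cite{how,yaj77}, but it does {\em not} say whether bound states exist. They correspond to eigenvalues embedded in the continuous spectrum, and the classical results on their disappearance concern weak fields \cite{yaj82}. For fields of arbitrary strength, Costin, Lebowitz and Stucchio \cite{cls} proved ionisation when $d=1$, $V=-2\delta$ and ${\cal E}$ is a trigonometric polynomial. They drew attention to the lack of results for large fields, even for short-range potentials. We settle this question for all bounded potentials of finite range.

\begin{thm}\label{main}
Let $l$ be nonconstant, and assume one of the following:
\begin{itemize}
\item[(i)] $d=1$ and $l$ is a trigonometric polynomial;
\item[(ii)] $d\geq2$ and $l$ is an entire function, for instance a trigonometric polynomial;
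\item[(iii)] $d\geq2$, $l$ is continuous, and $|l_j|>2R$ for some $j\neq0$.
\end{itemize}
Then (\ref{kh}) has no bound states. For every solution with $\phi(\cdot,0)\in L^2$ there is $\phi_+\in L^2$ such that
\begin{equation}\label{free}
\|\phi(\cdot,t)-e^{it\Delta}\phi_+\|_{L^2}\to0,\qquad t\to\infty .
\end{equation}
In particular, the probability of finding the particle in any bounded region tends to zero.
\end{thm}

No smoothness, sign, symmetry or smallness is required of $V$. The authors of \cite{cls} also raised the possibility that special fields with infinitely many harmonics support bound states. We show that this happens for the half-line analogue of their model.

\begin{thm}\label{trap}
Let $\frac12<\omega<1$. There exist nonzero real-analytic fields ${\cal E}$ of period $2\pi/\omega$ and mean zero, of arbitrarily small amplitude, for which the problem
\begin{equation}\label{robin}
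iu_t=-u_{yy}+{\cal E}(t)\,y\,u,\quad y>0,\qquad u_y(0,t)=-u(0,t),
\end{equation}
has a nonzero solution such that $|u|$ is periodic in $t$ and decays exponentially in $y$.
\end{thm}

Our strategy is taken from the analysis of moving boundaries by Fokas and Pelloni \cite{fp}. The proof of Theorem \ref{main} has three steps.

\smallskip
{\bf 1.} {\em Derive the global relation satisfied by a bound state.} Put
$$
\psi(y,t)=\phi(y+l(t),t),\qquad f=V\psi,\qquad E_n=\sigma+n\omega,
$$
and expand in {\em channels}, $\phi=\sum_n\phi_n(x)e^{-iE_nt}$ and $\psi=\sum_n\psi_n(y)e^{-iE_nt}$. We write $\hat h(k)=\int e^{-ik\cdot x}h\,dx$, and $k^2=k\cdot k$ for the bilinear square of $k\in\C^d$. For smooth $l$, the function $\mu=\hat\psi$ satisfies
\begin{equation}\label{ode}
\mu_t+i\big(k^2-k\cdot l'(t)\big)\mu=-i\hat f(k,t),
\end{equation}
which is the ODE studied in \cite{fp}. Multiplying by $e^{iE_nt-ik\cdot l(t)}$ and integrating over a period gives
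\begin{equation}\label{gr}
(E_n-k^2)\hat\phi_n(k)=F_n(k),
\end{equation}
where $F_n$ is the entire function
\begin{equation}\label{Fn}
F_n(k)=\frac1T\int_0^T\!\!\int_{|y|\leq R}e^{iE_ns-ik\cdot(y+l(s))}f(y,s)\,dy\,ds .
\end{equation}
Relation (\ref{gr}) also holds for continuous $l$. Indeed, it is the Fourier transform of $(\Delta+E_n)\phi_n=g_n$, where the $g_n\in L^2$ are the channel coefficients of the right hand side of (\ref{kh}). In particular $\phi_n\in H^2$.

The $g_n$ vanish for $|x|>\rho=R+\max|l|$. Call the channel $n$ {\em silent} if $\phi_n$ also vanishes there, and let $Q_n=\{k\in\C^d:k^2=E_n\}$. We shall use two classical facts.
\begin{itemize}
\item[(A)] Every channel with $E_n>0$ is silent. This is Rellich's lemma \cite{rel}: an $L^2$ solution of the Helmholtz equation outside a ball is zero.
\item[(B)] If $d\geq2$, the channel $n$ is silent if and only if $F_n=0$ on $Q_n$. Necessity follows from (\ref{gr}). Conversely, $E_n-k^2$ has no repeated factor, so $F_n/(E_n-k^2)$ is entire. By \cite[Theorem 7.3.2]{hor}, this quotient is the transform of a distribution supported in $|x|\leq\rho$, which by (\ref{gr}) is $\phi_n$.
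\end{itemize}

{\bf 2.} {\em Invert the integrals (\ref{Fn}) for large complex $k$.} In Section \ref{inv} we combine the $F_n$ into a function which depends essentially on the source at a single instant. This shows, for $d\geq2$, that silence passes from each channel to the one below it, provided that the motion is large compared with $R$.

\smallskip
{\bf 3.} {\em Make the motion large by passing to complex time.} In Section \ref{cont} we show that (A) forces $\psi$ to be holomorphic for $\im t>0$ when $l$ is entire. On the line $\im t=\beta$, the coefficient $l_j$ is replaced by $l_je^{j\omega\beta}$, while $R$ is unchanged. Step 2 therefore applies, however weak the field is.

\smallskip
These steps are combined in Section \ref{ion}. When $d=1$, each $Q_n$ is finite, and Step 2 is replaced by a Volterra equation across the support of $V$. Theorem \ref{trap} is proved in Section \ref{wall}.

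\section{The inversion of the global relation for large complex $k$}\label{inv}

Let $d\geq2$. A {\em null frame} is a vector $\theta=e+ie'$, where $e,e'\in\R^d$ are orthonormal. Then $\theta^2=0$, $\theta\cdot\bar\theta=2$, and $|\theta\cdot y|\leq|y|$ for real $y$. Hence
\begin{equation}\label{kn}
k_n(\lambda)=\lambda\theta+\frac{E_n}{4\lambda}\bar\theta\ \in Q_n,\qquad\lambda\in\C\setminus\{0\}.
\end{equation}
This parametrisation is {\em linear} in $E_n$, which allows the sum over the channels to be computed exactly. In the next statement, $l$ may be complex and $f$ is an arbitrary source.

\begin{prop}\label{invprop}
Let $l:\R\to\C^d$ be continuous and $T$-periodic, with mean zero. Let $f$ be locally integrable and vanish for $|y|>R$, and let $e^{i\sigma t}f$ be $T$-periodic. Define $F_n$ by (\ref{Fn}) and put $a_n(\lambda)=F_n(k_n(\lambda))$. Suppose that, for some integers $j\neq0$ and $m$,
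$$
|\theta\cdot l_j|\geq2R,\qquad a_n\equiv0\ \hbox{ whenever }\ j(n-m)>0 .
$$
Then $a_m\equiv0$.
\end{prop}

{\bf Proof:} Replacing $\sigma$ by $E_m$, we may assume that $m=0$. We treat $j>0$ and write $z=e^{i\omega t}$. For $j<0$ the proof is the same, with $z=e^{-i\omega t}$ and with $z^{|j|}$ in place of $z^j$.

{\bf (a)} For $N\geq1$ define
\begin{equation}\label{Bdef}
B(\lambda,z)=\sum_{n\in\Z}a_n(\lambda)\,e^{-n^2\omega^2/4N}e^{-in\omega t}.
\end{equation}
Only the terms with $n\leq0$ are present, and
$$
|a_n(\lambda)|\leq C\exp\big(C|\lambda|+C|E_n|/|\lambda|\big).
$$
Therefore $B$ is holomorphic for $\lambda\neq0$ and $z\in\C$, and $B(\lambda,0)=a_0(\lambda)$.

Write $x=y+l(s)$ and $w=\bar\theta\cdot x/(4\lambda)$. By (\ref{kn}), the exponential in (\ref{Fn}) equals $e^{iE_n(s-w)-i\lambda\theta\cdot x}$. The Poisson formula
$$
\frac1T\sum_ne^{-n^2\omega^2/4N}e^{in\omega\xi}=\sqrt{\frac N\pi}\sum_{p\in\Z}e^{-N(\xi+pT)^2},\qquad\xi\in\C,
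$$
then gives, for real $t$,
\begin{equation}\label{Binv}
B(\lambda,e^{i\omega t})=\sqrt{\frac N\pi}\int_\R\int_{|y|\leq R}e^{-N(s-t-w)^2}\,e^{i\sigma(s-w)-i\lambda\theta\cdot x}f(y,s)\,dy\,ds .
\end{equation}

{\bf (b)} We now estimate (\ref{Binv}). Since $l$ is bounded and uniformly continuous, there is $L\geq1$ such that
$$
2|\theta\cdot(l(s)-l(t))|\leq\frac R{10}+\frac L4(s-t)^2,\qquad s,t\in\R .
$$
Let $\Lambda\geq1$, choose $N=L\Lambda$, and let $\Lambda/3\leq|\lambda|\leq2\Lambda$. Then $|w|\leq C/\Lambda$. Thus $e^{-i\sigma w}$ is bounded, and
$$
\big|e^{-N(s-t-w)^2}\big|\leq e^{-N(s-t)^2/2+3N|w|^2}\leq Ce^{-N(s-t)^2/2}.
$$
Moreover,
$$
\im(\lambda\theta\cdot x)\leq R|\lambda|+\im\big(\lambda\theta\cdot l(t)\big)+\frac{R\Lambda}{10}+\frac N4(s-t)^2 .
$$
The integral of $e^{-N(s-t)^2/4}\|f(\cdot,s)\|_{L^1}$ over $s\in\R$ is bounded uniformly in $t$ and in $N\geq1$. It follows that
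\begin{equation}\label{Best}
\log|B(\lambda,e^{i\omega t})|\leq R|\lambda|+\im\big(\lambda\theta\cdot l(t)\big)+\frac{R\Lambda}{10}+\frac12\log\Lambda+C,
\end{equation}
with $C$ independent of $\Lambda$, $\lambda$ and $t$.

{\bf (c)} Finally, we let the spectral parameter depend on time. Given $\lambda_0$ with $|\lambda_0|=\Lambda$, put
$$
\lambda(z)=\lambda_0\Big(1+\frac23\eta z^j\Big),
$$
where $|\eta|=1$ is chosen so that $\lambda_0\eta\,\theta\cdot l_j=-i\Lambda|\theta\cdot l_j|$. The function $B(\lambda(z),z)$ is holomorphic near $|z|\leq1$, and equals $a_0(\lambda_0)$ at $z=0$. On the unit circle, the mean of $|\lambda(z)|$ is at most $\Lambda\sqrt{13}/3$, by the Cauchy--Schwarz inequality. Since $l$ has mean zero, the mean of $\im(\lambda(z)\theta\cdot l(t))$ is
$$
-\frac23\Lambda|\theta\cdot l_j|\leq-\frac43R\Lambda .
$$
The logarithm of the modulus of a holomorphic function is subharmonic, so (\ref{Best}) gives
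$$
\log|a_0(\lambda_0)|\leq\Big(\frac{\sqrt{13}}3-\frac43+\frac1{10}\Big)R\Lambda+\frac12\log\Lambda+C .
$$
The number in brackets is negative. Hence $a_0$, which is holomorphic in $\C\setminus\{0\}$, decays exponentially as $\lambda\to\infty$, uniformly in the direction. It has a zero of infinite order at infinity, and so vanishes identically.

{\bf QED}

\section{The continuation of bound states to complex time}\label{cont}

We shall use a standard inequality with Gaussian weight. Write $\|h\|_\tau=\|e^{\tau|y|^2}h\|_{L^2}$. If $h\in H^2(\R^d)$ has compact support, then
\begin{equation}\label{carl}
\tau\big(\|h\|_\tau^2+\|\nabla h\|_\tau^2\big)\leq\|(\Delta+E)h\|_\tau^2,\qquad\tau\geq1,\quad E\in\R .
\end{equation}
The uniformity in $E$ is essential, so we recall the proof. By density we may take $h$ smooth. With $v=e^{\tau|y|^2}h$, the right hand side is $\|(P+A)v\|^2$, where
$$
P=\Delta+4\tau^2|y|^2+E,\qquad A=-2\tau(2y\cdot\nabla+d).
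$$
Since $P$ is symmetric and $A$ is antisymmetric, this is at least
$$
\langle[P,A]v,v\rangle=8\tau q,\qquad q=\|\nabla v\|^2+4\tau^2\|yv\|^2 .
$$
On the other hand, $2\tau d\|v\|^2\leq q$ and $\|\nabla h\|_\tau^2=\|\nabla v-2\tau yv\|^2\leq2q$. This proves (\ref{carl}).

Let $\phi$ be a bound state, and let ${\cal N}$ be the set of its channels which are not silent. For real $\beta$ define
$$
S_\beta=\sum_{n\in{\cal N}}e^{\beta E_n},\qquad M_\beta=1+\sum_j(1+|j|\omega)|l_j|e^{|\beta j|\omega}.
$$
By (A), $S_\beta$ is finite for every $\beta>0$. If ${\cal N}$ is finite, then $S_\beta$ is finite for every $\beta$.

\begin{prop}\label{contprop}
Let $d\geq1$, let $l$ be entire, and let $Y>0$. There is a constant $C$ such that, whenever $S_\beta<\infty$,
\begin{equation}\label{hol}
\sum_ne^{2\beta E_n}\|\psi_n\|^2_{H^1(|y|<Y)}\leq S_\beta^2\exp(CM_\beta^4).
\end{equation}
In particular, $\psi(\cdot,t)$ is holomorphic for $\im t>0$, with values in $H^1(|y|<Y)$.
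\end{prop}

{\bf Proof:} Write $M=M_\beta$. The constants below do not depend on $\beta$.

{\bf (a)} We first obtain the estimate far from the potential. If $n\in{\cal N}$, then $E_n=-\kappa_n^2\leq0$, and $\phi_n(x)\cos(\kappa_ns)$ is harmonic in $(x,s)\in\R^{d+1}$ for $|x|>\rho$. A harmonic function on a ball of radius $r$ in $\R^{d+1}$ extends holomorphically to the concentric complex ball of radius $c_dr$, where it is bounded by $Cr^{-(d+1)/2}$ times its $L^2$ norm.

Apply this on the ball with centre $(y,0)$ and radius $|y|-\rho$. Note that $|l(t)|\leq M$ for $|\im t|\leq|\beta|$. We find that there is $C_0$ with the following property. If $|y|\geq R_1=Y+\rho+C_0M$, then $\phi_n(y+l(t))$ is holomorphic in this strip, and
$$
|\phi_n(y+l(t))|+|\nabla\phi_n(y+l(t))|\leq C\|\phi_n\|\leq C .
$$
For such $y$ we have, with convergence in $L^2(dy)$,
$$
\psi_m(y)=\sum_{n\in{\cal N}}\frac1T\int_0^Te^{i(E_m-E_n)t}\phi_n(y+l(t))\,dt .
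$$
Each integrand is periodic, so we may move the contour to $\im t=\beta$. This shows that the $e^{\beta E_m}\psi_m(y)$ are the channel coefficients of
$$
\sum_{n\in{\cal N}}e^{\beta E_n}e^{-iE_nt}\phi_n\big(y+l(t+i\beta)\big).
$$
This function and its gradient are bounded by $CS_\beta$. Parseval's identity gives
\begin{equation}\label{ext}
\sum_me^{2\beta E_m}\big(|\psi_m(y)|^2+|\nabla\psi_m(y)|^2\big)\leq CS_\beta^2,\qquad|y|\geq R_1 .
\end{equation}

{\bf (b)} We now carry this estimate inwards. The function $\psi$ satisfies
\begin{equation}\label{vel}
i\psi_t+\Delta\psi=V(y)\psi+il'(t)\cdot\nabla\psi,
\end{equation}
and therefore
$$
(\Delta+E_n)\psi_n=V\psi_n+\sum_jj\omega\,l_j\cdot\nabla\psi_{n-j}.
$$
The right hand side is bounded in $H^{-1}$, uniformly in $n$. Hence $\|\psi_n\|_{H^1}\leq C(1+|n|)$. It follows that the right hand side is in $L^2$, and that $\psi_n\in H^2$.

Let $\chi$ be a smooth cutoff, equal to $1$ for $|y|\leq R_1$ and to $0$ for $|y|\geq R_1+1$, with first and second derivatives bounded independently of $R_1$. The functions $v_n=\chi\psi_n$ satisfy
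$$
(\Delta+E_n)v_n=Vv_n+\sum_jj\omega\,l_j\cdot\nabla v_{n-j}+h_n,
$$
$$
h_n=[\Delta,\chi]\psi_n-\sum_jj\omega\,(l_j\cdot\nabla\chi)\psi_{n-j}.
$$
If $\beta=0$ and $S_0<\infty$, then (\ref{hol}) follows from the case $\beta>0$ by Fatou's lemma, so assume $\beta\neq0$. For $K>0$ introduce the weights
$$
w_n=\min\big(e^{\beta E_n},\,Ke^{-|\beta E_n|}\big).
$$
They decay exponentially, and satisfy $w_n\leq e^{|\beta j|\omega}w_{n-j}$. Hence
$$
X=\Big(\sum_nw_n^2\big(\|v_n\|_\tau^2+\|\nabla v_n\|_\tau^2\big)\Big)^{1/2}
$$
is finite. The $h_n$ are supported in $R_1\leq|y|\leq R_1+1$, where (\ref{ext}) holds. Applying (\ref{carl}) in each channel, and Young's inequality to the sums over $j$, we obtain
$$
\sqrt\tau\,X\leq(\|V\|_\infty+M)X+CMR_1^{d/2}e^{\tau(R_1+1)^2}S_\beta .
$$
Choose $\sqrt\tau=\|V\|_\infty+M+1$. Since $R_1\leq CM$, this gives $X\leq S_\beta\exp(CM^4)$. Letting $K\to\infty$ proves (\ref{hol}).

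{\bf QED}

\section{The ionisation problem for a periodically moving potential}\label{ion}

Theorem \ref{main} follows from the three propositions of this section.

\begin{prop}\label{high}
In cases (ii) and (iii) there are no bound states.
\end{prop}

{\bf Proof:} Suppose that $\phi$ is a bound state.

{\bf (a)} Since $l$ is real, $l_{-j}=\overline{l_j}$. We can therefore choose $j\geq1$ and $\beta\geq0$ such that
$$
|l_j|e^{j\omega\beta}>2R,
$$
with $\beta=0$ in case (iii) and $\beta>0$ in case (ii). Put
$$
l^\beta(t)=l(t+i\beta),\qquad f^\beta(y,t)=\sum_ne^{\beta E_n}V(y)\psi_n(y)e^{-iE_nt}.
$$
The source $f^\beta$ is square integrable over a period, by Proposition \ref{contprop} when $\beta>0$, and it vanishes for $|y|>R$. The path $l^\beta$ has mean zero, and its $j$th coefficient is $l_je^{j\omega\beta}$. Moving the contour term by term shows that the integrals (\ref{Fn}) formed with $l^\beta$ and $f^\beta$ are equal to $e^{\beta E_n}F_n(k)$.

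After multiplication by a unimodular constant, $l_j$ takes the form $pe-ip'e'$, with $p,p'\geq0$ and $e,e'$ orthonormal. For $\theta=e+ie'$ we then have $|\theta\cdot l_j|=p+p'\geq|l_j|$. Hence the open set of null frames satisfying
\begin{equation}\label{good}
|\theta\cdot l_j|e^{j\omega\beta}>2R
\end{equation}
is not empty. By (A) and (B), $F_n$ vanishes on $Q_n$ for all large $n$. Proposition \ref{invprop} and downward induction give, for each such frame,
\begin{equation}\label{van}
F_n\Big(\lambda\theta+\frac{E_n}{4\lambda}\bar\theta\Big)=0,\qquad n\in\Z,\quad\lambda\neq0 .
\end{equation}

{\bf (b)} We show that every channel is silent. Let first $d\geq3$. The null frames form a connected real-analytic manifold, so (\ref{van}) holds for all of them. Every $k\in Q_n$ lies in the complexification of a real plane. It can therefore be written as $\lambda\theta+\lambda'\bar\theta$, with $4\lambda\lambda'=E_n$. If $k\neq0$ we can arrange that $\lambda\neq0$, by exchanging $\theta$ and $\bar\theta$ if necessary. Thus $F_n=0$ on $Q_n$, and (B) applies.

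Let now $d=2$, and fix a frame satisfying (\ref{good}). If $E_n\neq0$, the curve (\ref{kn}) is the whole of $Q_n$, so the channel $n$ is silent. If $E_m=0$ for some $m$, then $Q_m$ consists of the two lines $\C\theta$ and $\C\bar\theta$, and (\ref{van}) covers only the first.

To treat the second line, note that we now have ${\cal N}\subset\{m\}$. Hence $S_{-\beta}<\infty$, and the construction in (a) is also valid with $-\beta$ in place of $\beta$. The coefficient of $l^{-\beta}$ with index $-j$ is $\overline{l_j}e^{j\omega\beta}$. By (\ref{good}), Proposition \ref{invprop} applies to $l^{-\beta}$ and $f^{-\beta}$, with the frame $\bar\theta$ and the index $-j$. Its hypothesis on the $a_n$ holds because all channels $n<m$ are silent. Thus $F_m$ vanishes on $\C\bar\theta$, and the channel $m$ is silent too.

{\bf (c)} All the $\phi_n$ are now supported in $|x|\leq\rho$. By (\ref{carl}) and Parseval's identity,
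$$
\tau\sum_n\|\phi_n\|_\tau^2\leq\sum_n\|g_n\|_\tau^2\leq\|V\|_\infty^2\sum_n\|\phi_n\|_\tau^2<\infty .
$$
Taking $\tau$ large gives $\phi=0$, a contradiction.

{\bf QED}

\begin{rem}
{\em In case (iii) we did not use that the potential moves rigidly. The proof applies to any bounded $T$-periodic potential $W(x,t)$ which vanishes for $|x-l(t)|>R$.}
\end{rem}

\begin{prop}\label{one}
In case (i) there are no bound states.
\end{prop}

{\bf Proof:} Suppose that $\phi$ is a bound state. Let $J\geq1$ be the degree of $l$, and let $Y=\rho+\max|l|+1$. We use Proposition \ref{contprop} on $|y|<Y+1$. For $\im t>0$, the function $\psi$ is holomorphic in $t$ and satisfies (\ref{vel}), so it is $C^1$ in $y$.

{\bf (a)} In one dimension a channel with $E_n=0$ is also silent, because a linear function in $L^2$ of a half-line is zero. For $E_n=-\kappa_n^2<0$ and $x>\rho$ we have $\phi_n(x)=c_ne^{-\kappa_n(x-\rho)}$, where $|c_n|^2\leq2\kappa_n\|\phi_n\|^2$. Therefore, for $y$ near $Y$,
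$$
\psi(y,t)=\sum_{E_n<0}c_ne^{-\kappa_n(y+l(t)-\rho)+i\kappa_n^2t}.
$$
The series converges locally uniformly for $\im t\geq0$, and so represents the continuation of $\psi$. With $\kappa=\min\kappa_n>0$, it gives
\begin{equation}\label{data}
|\psi(Y,t)|+|\psi_y(Y,t)|\leq Ce^{-\kappa\re l(t)}\quad\hbox{if }\ \im t\geq1,\ \ \re l(t)\geq0 .
\end{equation}

{\bf (b)} Put $b=il'$. As $\im t\to+\infty$,
$$
l(t)\sim l_Je^{-iJ\omega t},\qquad b(t)\sim J\omega\,l_Je^{-iJ\omega t}.
$$
Fix a real $t_0$ with $\re(l_Je^{-iJ\omega t_0})>0$. There are $\delta,c>0$ such that, for large $\beta$, both $\re l$ and $\re b$ exceed $b_*=ce^{J\omega\beta}$ on the disc $D=\{|t-t_0-i\beta|\leq\delta\}$.

Equation (\ref{vel}) reads $\psi_{yy}-b\psi_y=(V-i\partial_t)\psi$. Integrating from $y=Y$, we obtain the Volterra equation $\psi=\psi^0+{\cal T}\psi$, where
$$
\psi^0(y,t)=\psi(Y,t)-\psi_y(Y,t)\,G(Y-y,t),\qquad G(s,t)=\frac{1-e^{-b(t)s}}{b(t)},
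$$
$$
({\cal T}h)(y,t)=\int_y^YG(y'-y,t)\big(V(y')-i\partial_t\big)h(y',t)\,dy' .
$$
For $s\geq0$ and $t\in D$ we have $|G|\leq2/b_*$.

Let $h$ be bounded on $[-Y,Y]\times D$ and holomorphic in $t$. To estimate ${\cal T}^mh$, use Cauchy's inequality on $m$ concentric discs whose radii decrease by $\delta/m$. The iterated integral contributes $(2Y)^m/m!$, so that
$$
|{\cal T}^mh(y,t_0+i\beta)|\leq\frac1{m!}\Big(\frac{4Y(\|V\|_\infty+m/\delta)}{b_*}\Big)^m\sup|h|\leq\Big(\frac C{b_*}\Big)^m\sup|h| .
$$
For large $\beta$ we have $C/b_*\leq\frac12$. Then ${\cal T}^m\psi\to0$ at the centre of $D$, and $\psi=\sum_m{\cal T}^m\psi^0$ there. By (\ref{data}),
\begin{equation}\label{decay}
|\psi(y,t_0+i\beta)|\leq C\exp\big(-c\kappa e^{J\omega\beta}\big),\qquad|y|\leq Y .
\end{equation}
If instead $\re(l_Je^{-iJ\omega t_0})<0$, the reflection $y\to-y$, $l\to-l$ yields the same bound.

{\bf (c)} Fix $|y|\leq Y$, and consider $H(z)=e^{i\sigma t}\psi(y,t)$ as a function of $z=e^{i\omega t}$. It is holomorphic for $0<|z|<1$. Since $M_\beta\leq Ce^{J\omega\beta}$ for $\beta>0$, estimate (\ref{hol}) gives $|H(z)|\leq\exp(C|z|^{-4J})$ for small $z$. By (\ref{decay}), $H$ tends to zero faster than any power of $z$ along all but $2J$ of the rays ending at the origin.

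Divide a small punctured disc into sectors of opening less than $\pi/(4J)$, whose edges are not among the exceptional rays. By the Phragm\'en--Lindel\"of theorem, $H$ is bounded in each sector. Hence it is holomorphic at the origin, where it has a zero of infinite order, and $H\equiv0$.

Thus $f=V\psi=0$. By (\ref{gr}), all the $\phi_n$ vanish, a contradiction.

{\bf QED}

\begin{prop}\label{scat}
If (\ref{kh}) has no bound states, then (\ref{free}) holds for every solution with $\phi(\cdot,0)\in L^2$.
\end{prop}

{\bf Proof:} This is the argument of Howland and Yajima \cite{how,yaj77}. We include it because $V$ is not assumed to be smooth.

{\bf (a)} On $L^2(\R/T\Z;L^2(\R^d))$ consider
$$
{\cal K}_0=-i\partial_t-\Delta,\qquad{\cal K}={\cal K}_0+W,\qquad W=V(x-l(t)).
$$
By assumption, ${\cal K}$ has no eigenvalues. Let $\chi$ be the indicator function of $|x|\leq\rho$. The compact operator $\chi(-\Delta-\zeta)^{-1}\chi$ continues holomorphically from $\im\zeta>0$ across $\R\setminus\{0\}$. Its norm is $O(|\zeta|^{-1/2})$ as $|\re\zeta|\to\infty$ with $\im\zeta$ bounded \cite{vai}. Since ${\cal K}_0=\bigoplus_n(-\Delta+n\omega)$, the operator $\Gamma(\zeta)=\chi({\cal K}_0-\zeta)^{-1}\chi$ is compact and continues across $\R\setminus\omega\Z$. By the analytic Fredholm theorem,
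$$
\chi({\cal K}-\zeta)^{-1}\chi=(1+\Gamma(\zeta)W)^{-1}\Gamma(\zeta)
$$
is locally bounded up to the real axis outside a closed countable set. The spectral projection of ${\cal K}$ on this set is zero.

The theory of locally smooth perturbations \cite[Theorems XIII.30 and XIII.31]{rs} shows that $e^{is{\cal K}_0}e^{-is{\cal K}}$ converges strongly, as $s\to\infty$, on the spectral subspace of ${\cal K}$ for each compact interval avoiding that set. By density, it converges on the whole space.

{\bf (b)} Apply this, with $s=nT$, to the restriction of $\phi$ to $0\leq t<T$. The operator $e^{-inT{\cal K}}$ maps this restriction to $\phi(t+nT)$. Hence $e^{-inT\Delta}\phi(t+nT)$ converges in $L^2((0,T);L^2)$. Since $\chi e^{inT\Delta}\to0$ strongly, it follows that
$$
\int_0^T\|\chi\phi(t+nT)\|^2\,dt\to0 .
$$
Put $\Omega(t)=e^{-it\Delta}\phi(t)$. Then $\|\Omega'(t)\|\leq\|V\|_\infty\|\chi\phi(t)\|$, so the oscillation of $\Omega$ on $[nT,(n+1)T]$ tends to zero. As $\Omega(t+nT)$ converges in $L^2((0,T);L^2)$, the limit $\phi_+=\lim_{t\to\infty}\Omega(t)$ exists.

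{\bf QED}

\section{The trapping of a particle by a moving boundary}\label{wall}

In the Kramers--Henneberger frame, (\ref{robin}) is the free Schr\"odinger equation in the domain $x>l(t)$. In terms of $\psi$ and $b=il'$ it reads
\begin{equation}\label{rob2}
i\psi_t+\psi_{yy}=b\psi_y,\quad y>0,\qquad\psi_y+\psi=\tfrac12b\psi,\quad y=0 .
\end{equation}
For $b=0$ there is the solution $e^{-y+it}$. Radiation can escape in one direction only, so each channel with $E_n>0$ imposes one condition. We satisfy it by choosing the $n$th harmonic of the motion.

\smallskip
{\bf Proof of Theorem \ref{trap}:}
{\bf (a)} We look for
$$
b=\sum_jb_je^{-ij\omega t},\qquad\psi=e^{-i(s-1)t}\Big(e^{-y}+\sum_nv_n(y)e^{-in\omega t}\Big),
$$
where $s$, $b_j$ and $v_n$ are real, $b_{-j}=-b_j$, $b_1=\varepsilon$ and $v_0(0)=0$. The function $l$ with coefficients $l_j=b_j/(j\omega)$ is then real, and $\psi\not\equiv0$. With $e_n=n\omega-1$, problem (\ref{rob2}) becomes
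\begin{align}
v_n''+e_nv_n+(b_n+s\delta_{n0})e^{-y}&=h_n,& h_n&=\sum_jb_jv'_{n-j}-sv_n,\label{r1}\\
v_n'(0)+v_n(0)-\tfrac12b_n&=r_n,& r_n&=\tfrac12\sum_jb_jv_{n-j}(0).\label{r2}
\end{align}
We have $e_n=k_n^2>0$ for $n\geq2$, and $e_n=-\kappa_n^2<0$ for $n\leq1$. Fix $0<\delta<\kappa_1=\sqrt{1-\omega}$, and write $|h|_\delta=\sup_{y\geq0}e^{\delta y}|h(y)|$. We measure the unknown $X=((v_n),(b_j)_{j\geq1},s)$ and the pair $(h,r)$ in the norms
$$
\sum_ne^{|n|}\big(|v_n|_\delta+|v_n'|_\delta\big)+\sum_{j\geq1}e^j|b_j|+|s|,\qquad\sum_ne^{|n|}\big(|h_n|_\delta+|r_n|\big).
$$
Then $(h,r)$ is a bounded quadratic function of $X$.

{\bf (b)} Regard $\varepsilon$, $h$ and $r$ as given, and solve the linear equations on the left of (\ref{r1}) and (\ref{r2}). For $n\geq2$, put
$$
w_n(y)=\int_y^\infty\frac{\sin k_n(y'-y)}{k_n}\,h_n(y')\,dy',
$$
$$
b_n=2\big(w_n'(0)+w_n(0)-r_n\big),\qquad v_n=w_n-\frac{b_n}{n\omega}e^{-y}.
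$$
Together with $b_1=\varepsilon$ and $b_{-j}=-b_j$, this determines all the $b_j$. For $n\leq1$, put $v_n=w_n+c_ne^{-\kappa_ny}$, where
$$
w_n(y)=-\int_0^\infty\frac{e^{-\kappa_n|y-y'|}}{2\kappa_n}\big(h_n(y')-(b_n+s\delta_{n0})e^{-y'}\big)\,dy' .
$$
If $n\neq0$, condition (\ref{r2}) is
$$
(1-\kappa_n)c_n=r_n+\tfrac12b_n-w_n'(0)-w_n(0).
$$
If $n=0$, then $\kappa_0=1$, and (\ref{r2}) and $v_0(0)=0$ are satisfied by
$$
s=2r_0+2\int_0^\infty e^{-y}h_0\,dy,\qquad c_0=-w_0(0).
$$
We have $k_n\geq k_2>0$ and $\kappa_n\geq\kappa_1>\delta$, and $(1+\kappa_n)/|1-\kappa_n|$ is bounded for $n\neq0$. These formulae therefore define a bounded linear map $(\varepsilon,h,r)\mapsto X$.

{\bf (c)} It is thus enough to solve an equation $X=\varepsilon X_0+{\cal B}(X,X)$, with ${\cal B}$ bounded and bilinear. For small $\varepsilon\neq0$, the contraction principle gives a solution of norm $O(\varepsilon)$. The $b_j$ decay exponentially and $b_1\neq0$, so ${\cal E}=l''/2$ is a nonzero real-analytic field of size $O(\varepsilon)$. The series for $\psi$ is a classical solution of (\ref{rob2}). Finally, $|u|=|\psi|$ is periodic in $t$ and bounded by $Ce^{-\delta y}$.

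{\bf QED}

\section{Conclusions}

The argument above rests on a property of the integrals
$$
\int e^{ik^2s-ik\cdot l(s)}f(s)\,ds
$$
which does not depend on the potential. If $d\geq2$, a periodic source carried by a ball that moves far enough cannot be silent in all the open channels unless it is silent in the closed ones as well. The rigidity of the potential is used only to continue the solution to complex time.

From Fokas and Pelloni \cite{fp} we took the ODE (\ref{ode}), and the idea of eliminating an unknown source by inverting the global relation through its behaviour at large complex $k$. Their inversion formula requires $l''>0$, and so is not available for a periodic motion. In their construction, the time from which the ODE is integrated depends on $k$. In Proposition \ref{invprop}, it is $k$ that depends on time.

The closest earlier result is that of \cite{cls}. The continuation in $e^{i\omega t}$ and the Phragm\'en--Lindel\"of argument in Proposition \ref{one} are taken from that paper. There the potential is supported at a point, so the two exterior series can be matched directly. The new ingredients here are the inversion in Section \ref{inv} and the two ways of crossing an extended potential, namely Proposition \ref{contprop} and the Volterra equation in Proposition \ref{one}. Complex null vectors are familiar from inverse problems \cite{su}, and Gaussian filters in time from unique continuation \cite{tat}. Commutator inequalities like (\ref{carl}) are also standard in unique continuation; see for instance \cite{ekpv}.

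Other results for forcing of arbitrary size concern perturbations which are not of dipole form. They include the delta well of variable strength \cite{cclr}, for which special non-ionising forcings were found, and the Coulomb potential with a compactly supported radial forcing \cite{clt}; see also the review \cite{clst}. For dipole fields, the general theory of \cite{ms} describes bound states without deciding whether they exist. The regime of large amplitude is the one in which long lifetimes are predicted in the physics literature \cite{gav}. Theorem \ref{main} shows that, for the potentials and fields it covers, this stabilisation is never permanent.

Some questions remain. Our proof uses the compact support of $V$, and gives no rate of ionisation. For a bounded potential, it does not cover motions which are neither entire nor large, nor, when $d=1$, motions with infinitely many harmonics. Theorem \ref{trap} shows that exceptional fields exist in the presence of a wall. We do not know whether they exist without one.

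\end{document}
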